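\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\def\Z{{\mathbb Z}} \def\R{{\mathbb R}} \def\L{{\mathbb L}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\hur}{hur}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Isotopy of complexes is decidable\\ in codimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a finite simplicial complex of dimension at most $m-3$.
We construct an algorithm deciding whether two given piecewise linear embeddings $K\to S^m$ are isotopic.
Such algorithms were available for $2m\ge3\dim K+4$ and for simply connected manifolds $K$.
For $m\ge5$ the bound $m-3$ is sharp.
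The proof reduces isotopy to a homotopy problem on the complements of the links of all simplices of $K$.
That problem is solved by a chain of exact sequences whose groups are computed one after another.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{General motivation}\label{s:mot}

Our subject is the algorithmic form of the Knotting Problem:
{\it given two embeddings of a finite simplicial complex $K$ into $S^m$, decide whether they are isotopic.}
The Knotting Problem is surveyed in \cite{Sk06}.
Embeddings and isotopies are {\it piecewise linear} (PL) unless stated otherwise.
One can read \S\ref{s:stat} and \S\ref{s:cor} without the present subsection.

Put $k:=\dim K$.
For $k=m-2\ge3$ there is no algorithm, already when $K=S^k$ \cite{NW96}.
For $2m\ge3k+4$ there is one.
Indeed, isotopy then reduces to equivariant homotopy of maps of the deleted product \cite{We67}, and the latter is decidable in this range \cite{CKV}.

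For $k\le m-3$ and $2m<3k+4$ the deleted product does not determine the isotopy class in general.
Here Nabutovsky and Weinberger gave an algorithm for simply connected manifolds \cite{NW99}.
There are also explicit classifications for special manifolds, for example for smooth links \cite{Ha66} and smooth knotted tori \cite{Sk15}.
As far as I know, the problem was open for general complexes, and even for manifolds that are not simply connected.

There were reasons to expect a negative answer.
The homotopy theory involved is unstable, and unstable extension problems are undecidable \cite{CKM}.
Undecidability of the {\it existence} of embeddings was announced in \cite{FWZ}; see \cite{Sk20} on a gap in the proof.
Manin and Weinberger \cite[\S1.2]{MW} mention evidence that classification up to isotopy is undecidable in most of this range.
We show that two given embeddings can nevertheless always be compared.

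Part of the proof has a formal analogue in Skopenkov's paper \cite{Sk15}.
There a torus is cut into a strip and a cell.
If two embeddings agree on the strip, then their difference is a link, defined up to the action of self-isotopies of the strip.
Group structures turn this description into an exact sequence, and a twisting construction of Zeeman makes the indeterminacy explicit.

Our argument for an arbitrary complex also involves group structures and exact sequences.
We use the links of all simplices at once, and the induction goes over Postnikov stages instead of cells.
At each step the part already matched has a group of symmetries, which acts on an analogue of the linking coefficient.
The new symmetries are produced by twisting, so generators of the next group can be written down.
No theorem of \cite{Sk15} is used.

\subsection{Statements of main results}\label{s:stat}

A {\it complex} is a non-empty finite simplicial complex, and $S^m$ is the oriented boundary of the standard $(m+1)$-simplex.
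Isotopy means ambient isotopy.
An embedding is given to an algorithm as a map that is linear on the simplices of a subdivision, all vertices and their images being rational.

\begin{Theorem}\label{t:main}
There is an algorithm that takes a number $m$, a complex $K$ with $\dim K\le m-3$ and embeddings $f,g:K\to S^m$, and decides whether $f$ and $g$ are isotopic.
\end{Theorem}

By general position, $S^m$ can be replaced here with $\R^m$.
Theorem \ref{t:main} is a combination of a geometric and an algorithmic result, for which we need some definitions.

\smallskip
{\bf Definition of $P$-complexes and $P$-maps.}
Let $P$ be a finite poset.
A {\it $P$-complex} is a CW complex $X$ whose cells $e$ carry labels $\ell(e)\in P$ such that for each $p\in P$ the cells with $\ell(e)\le p$ form a subcomplex $X_p$.
It is {\it simply connected} if each $X_p$ is non-empty and simply connected.
A {\it $P$-map} $h:X\to Y$ is a continuous map such that $h(X_p)\subset Y_p$ for each $p$.
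A {\it $P$-homotopy} is a homotopy through $P$-maps.

\smallskip
{\bf Definition of the exterior $X(f)$.}
Assume that $\dim K\le m-3$ and that $f$ identifies $K$ with a full subcomplex of a PL triangulation $T$ of $S^m$.
Let $P$ be the set of simplices of $K$, including the empty one, ordered by {\it reverse} inclusion.
Denote the barycenter of a simplex $\gamma$ by $\widehat\gamma$.
The {\it exterior} $X=X(f)$ consists of the simplices
$$[\widehat\gamma_0,\dots,\widehat\gamma_r],\quad\text{where}\quad\gamma_0\subset\dots\subset\gamma_r\ \text{ are simplices of $T$ not in $K$}.$$
The label of this simplex is $\gamma_0\cap K$; it belongs to $P$ because $K$ is full.
Thus $X$ is a $P$-complex, and $X_\alpha$ is given by the condition $\gamma_0\supset\alpha$.

The joins $\alpha*\beta$, where $\alpha\in P$ and $\beta$ is a simplex of $X_\alpha$ or is empty, form a triangulation $T'$ of $S^m$.
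This is the derived subdivision of $T$ relative to $K$.
The link $L_\alpha$ of $\alpha$ in $T'$ is a sphere of dimension $s=m-1-\dim\alpha\ge2$; in particular, $L_\emptyset=S^m$.
Its vertices are divided between the two full subcomplexes $\lk_K\alpha$ and $X_\alpha$.
So $X_\alpha$ is a deformation retract of $L_\alpha-\lk_K\alpha$.
Since $\dim\lk_K\alpha\le s-3$, the $P$-complex $X$ is simply connected.

\smallskip
{\bf Definition of the isomorphisms $\varphi^{fg}_\alpha$.}
Orient the simplices of $K$.
Then the spheres $L_\alpha$ become oriented, and Alexander duality gives isomorphisms
$$\widetilde H_j(X_\alpha)\cong\widetilde H^{s-j-1}(\lk_K\alpha),\quad\text{where}\quad\widetilde H^{-1}(\emptyset)=\Z.$$
The right-hand side does not depend on $f$.
So for two embeddings $f,g$ as above we obtain isomorphisms
$\varphi^{fg}_\alpha:H_*(X(f)_\alpha)\to H_*(X(g)_\alpha)$.
In degree 0 we take the canonical isomorphism.

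\begin{Theorem}[proved in \S\ref{s:crit}]\label{t:crit}
Let $m\ge5$ and $\dim K\le m-3$.
Let each of $f,g$ identify $K$ with a full subcomplex of some PL triangulation of $S^m$.
Then the following conditions are equivalent.

(1) The embeddings $f$ and $g$ are isotopic.

(2) There is a continuous map $F:S^m\to S^m$ of degree $1$ such that $Ff=g$ and $F^{-1}(gK)=fK$.

(3) Some $P$-map $X(f)\to X(g)$ induces all the isomorphisms $\varphi^{fg}_\alpha$.
\end{Theorem}

\begin{Theorem}[proved in \S\ref{s:alg}]\label{t:alg}
There is an algorithm that takes a finite poset $P$, finite simply connected simplicial $P$-complexes $X,Y$ and isomorphisms $\varphi_p:H_*(X_p)\to H_*(Y_p)$, $p\in P$, and decides whether some $P$-map $X\to Y$ induces all $\varphi_p$.
\end{Theorem}

\begin{proof}[Deduction of Theorem \ref{t:main}]
If $m\le4$, then $m\ge2\dim K+2$, so $f$ and $g$ are isotopic by general position.

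Let $m\ge5$.
Construct two triangulations of $S^m$ in which $f$ and $g$, respectively, are simplicial on some subdivisions of $K$.
Take a common subdivision of these two subdivisions, and extend it by coning to both triangulations of $S^m$.
Then subdivide all three complexes barycentrically.
These steps need only linear algebra over the rationals, and they achieve the assumption of Theorem \ref{t:crit}.
Alexander duality is given by cap products of simplicial chains, so the isomorphisms $\varphi^{fg}_\alpha$ are computable.
Now check condition (3) by Theorem \ref{t:alg}.
\end{proof}

{\it Plan of the paper.}
Theorem \ref{t:alg} is deduced in \S\ref{s:alg} from four lemmas, which are stated in \S\ref{s:groups} and proved in \S\S\ref{s:prgr}--\ref{s:prorb}.
The proof of Theorem \ref{t:crit} in \S\ref{s:crit} uses only the first paragraph of \S\ref{s:conv}.

\subsection{Corollaries}\label{s:cor}

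\begin{Corollary}\label{c:main}
(a) Let $m\ge5$.
Isotopy of embeddings into $S^m$ of complexes of dimension at most $k$ is decidable if and only if $k\le m-3$.

(b) There is a computable function $B$ with the following property.
If $\dim K\le m-3$, and isotopic embeddings $f,g:K\to S^m$ are given by $b$ bits, then $Ff=g$ for some orientation-preserving PL homeomorphism $F$ of $S^m$ given by at most $B(b)$ bits.

(c) For $\dim K\le m-3$ and an embedding $f:K\to S^m$, one can decide whether $f$ is isotopic to its mirror image.
One can also decide whether a given PL homeomorphism of $fK$ extends to an orientation-preserving PL homeomorphism of $S^m$.
\end{Corollary}

\subsection{Proofs of corollaries, remarks}

\begin{proof}[Proof of Corollary \ref{c:main}]
(a) The `if' part is Theorem \ref{t:main}.
By \cite{NW96}, it is undecidable whether some PL homeomorphism takes a given embedding $S^{m-2}\to S^m$ to the standard one.
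The standard embedding is fixed by a reflection, so the homeomorphism can be assumed to preserve orientation.
Such a homeomorphism of $S^m$ is isotopic to the identity.
This gives the `only if' part.

(b) If $f,g$ are isotopic, then some $F$ exists.
Subdivide the triangulations from the deduction of Theorem \ref{t:main} so that $f,g,F$ become simplicial.
A small move of each new vertex inside its open carrier takes a subdivision to a subdivision.
We can move the vertices in $K$ and their images consistently, so all vertices can be made rational.
Hence $F$ can be found by enumeration.
Do this for each of the finitely many inputs of at most $b$ bits on which the algorithm says `yes', and take the maximal size.

(c) Apply Theorem \ref{t:main} to $f$ and to the composition of $f$ with a reflection, or with the given homeomorphism.
\end{proof}

\begin{Remark}[relation to earlier results]\label{r:ear}
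(a) For manifolds $K$, Theorem \ref{t:crit} is a form of the uniqueness part of the Browder--Casson--Sullivan--Wall theorem \cite[\S11]{Wa70}.
For complexes it is close to the classification of stratified spaces with simply connected links by Cappell and Weinberger \cite{CW91, We94}.
I do not claim the surgery computation of \S\ref{s:crit} as new.
What we need in addition is the finite model $X(f)$, all of whose pieces are simply connected whatever $\pi_1(K)$ is.

(b) For one-element $P$, Theorem \ref{t:alg} is close to the recognition of simply connected homotopy types in \cite{NW99}, which uses arithmetic groups.
Our proof needs only nilpotent actions.
Their appearance for self-equivalences goes back to Dror and Zabrodsky \cite{DZ}.
The idea of carrying polycyclic groups up a Postnikov tower is due to Filakovsk\'y and Vok\v r\'inek \cite{FV}, who used it to decide homotopy of two given maps.
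Lemma \ref{l:orb} is standard in computational group theory, and assertion (G) of \S\ref{s:prnil} is the well-known `ghost lemma'.
\end{Remark}

\begin{Remark}[what is not proved]
The algorithm uses exhaustive enumeration, and I give no explicit bound for its running time.
It neither lists the isotopy classes nor decides whether an embedding exists.
Smooth isotopy, and ambient manifolds other than $S^m$ and $\R^m$, are not treated.
\end{Remark}

\section{Proofs}

\subsection{Conventions on $P$-complexes}\label{s:conv}

The usual cell-by-cell arguments work for $P$-complexes: a cell with label $p$ is treated inside the subspace with index $p$.
So we have cellular approximation, homotopy extension and obstruction theory.
We also have the Whitehead theorem: a $P$-map that is a homotopy equivalence on each $X_p$ is a $P$-homotopy equivalence.

In \S\S\ref{s:conv}--\ref{s:prnil} all maps and homotopies are $P$-maps and $P$-homotopies.
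Statements on homotopy and homology groups are meant for each $p\in P$, and we often omit $p$.
Denote by $[X,Y]$ the set of homotopy classes.

Denote by $CX$ the cellular chain complex.
Chain maps and chain homotopies $CX\to CY$ must take each $CX_p$ to $CY_p$.
Denote by $[CX,CY]$ the group of chain homotopy classes, and by $h_*$ the class induced by a map $h$.
A class inducing isomorphisms in homology is invertible, again by the cell-by-cell argument.

Finitely generated abelian groups are given by finite presentations.
Kernels, images and preimages of their homomorphisms are computable.
In particular, $[CX,CY]$ is computable if $X$ is finite and $Y$ has finite computable skeleta.

A simplicial approximation to a $P$-map is a $P$-map that is $P$-homotopic to it.
So maps and homotopies defined on a finite complex can be enumerated up to homotopy.
If we know that maps and homotopies with some checkable property exist, then we find them {\it by enumeration}.

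Homotopy groups of a finite simply connected complex are computable \cite{Br57}, together with simplicial representatives of generators \cite{FFWZ}.
The class of a given spheroid is then found by enumeration.
So the Hurewicz homomorphisms, denoted by $\hur$, and the homomorphisms induced by inclusions are computable.

\subsection{Group structures and exact sequences}\label{s:groups}

Fix $X,Y$ and $\varphi=(\varphi_p)$ as in Theorem \ref{t:alg}.
Fix $N\ge\max\{\dim X,\dim Y,1\}$.

\smallskip
{\bf Definition of the Postnikov stages $Y\subset Y[N]\subset\dots\subset Y[1]$.}
To obtain $Y[n]$ from the preceding complex, do the following for $j=n+1,n+2,\dots$ in turn.
For each $p$ attach $(j+1)$-cells with label $p$ along finitely many generators of $\pi_j$ of the subcomplex with index $p$.
The new cells have dimension at least $n+2$.
So the inclusion $i:Y\to Y[n]$ is an isomorphism on $\pi_j$ for $j\le n$, while $\pi_j(Y[n])=0$ for $j>n$.
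Each skeleton of $Y[n]$ is finite, and can be computed and triangulated.

Call $h:X\to Y[n]$ a {\it Postnikov section} if it is an isomorphism on $\pi_j$ for $j\le n$.
By obstruction theory,

\smallskip
{\bf (P)} composition with a Postnikov section $h$ is a bijection $[Y[n],Y[n]]\to[X,Y[n]]$.
\smallskip

In particular, we identify $[Y,Y[n]]$ with the monoid $[Y[n],Y[n]]$.
The algorithm stores an element of this monoid as a map of $Y$.
When necessary, it extends this map to a finite skeleton of $Y[n]$ by enumeration.
So compositions, inverses of invertible elements, and induced chain maps in any finite range of degrees are computable.

\smallskip
{\bf Definition of $\Phi,U,S_n,S_n^+,G_n,G_n^+$ and $\nu$.}
Let $\Phi\subset[CX,CY]$ be the set of classes inducing $\varphi$.
Let $U\subset[CY,CY]$ be the group of classes inducing the identity in homology.
For $1\le n\le N$ put
$$S_n:=\{(h,\phi)\in[X,Y[n]]\times\Phi\ :\ h_*=i_*\phi\ \text{ in }[CX,CY[n]]\}.$$
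For $n<N$ and $h:X\to Y[n+1]$ denote by $h'$ the composition of $h$ with the inclusion into $Y[n]$.
Put
$$S_n^+:=\{(h,\phi)\in[X,Y[n+1]]\times\Phi\ :\ (h',\phi)\in S_n\ \text{ and }\ h_*=i_*\varphi\text{ on }H_{n+1}(X)\}.$$
Define $\nu:S_n^+\to S_n$ by $\nu(h,\phi):=(h',\phi)$.
Clearly, $S_{n+1}\subset S_n^+$.

Denote by $G_n$ and $G_n^+$ the sets $S_n$ and $S_n^+$ for $X=Y$ and $\varphi=\id$.

\begin{Lemma}[Group Structure Lemma; proved in \S\ref{s:prgr}]\label{l:gr}
The formula $(g,u)(h,\phi):=(gh,u\phi)$ defines group structures on $G_n$ and $G_n^+$, and actions of these groups on $S_n$ and $S_n^+$, respectively.
Each of the actions has at most one orbit.
The map $\nu:G_n^+\to G_n$ is a homomorphism.
\end{Lemma}

{\bf Definition of the twisting map $\zeta$ and of $R_n$.}
A {\it cocycle} $c$ assigns to each oriented $(n+1)$-cell $e$ of $Y$ an element $c(e)\in\pi_{n+1}(Y_{\ell(e)})$ so that $c(\partial e')=0$ in $\pi_{n+1}(Y_{\ell(e')})$ for each $(n+2)$-cell $e'$.
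A cocycle induces homomorphisms $c_*:H_{n+1}(Y_p)\to\pi_{n+1}(Y_p)$, natural in $p$.

Change the inclusion $Y\to Y[n+1]$ on each $(n+1)$-cell $e$ by adding the spheroid $c(e)$.
Since $c$ is a cocycle and $\pi_j(Y[n+1])=0$ for $j>n+1$, the result extends from the $(n+1)$-skeleton to $Y$, uniquely up to homotopy.
Denote the extension by $\zeta_c\in[Y,Y[n+1]]$.

Let $R_n$ be the group of cocycles $c$ such that $\hur\circ\,c_*=0$ for each $p$.
Put
$$\overline c:=c_*\circ\hur:\pi_{n+1}(Y_p)\to\pi_{n+1}(Y_p)\quad\text{and}\quad(cc')(e):=\overline c(c'(e)).$$

For a nilpotent ring $R$ denote by $1+R$ the group of symbols $1+c$, $c\in R$, with the product $(1+c)(1+c'):=1+(c+c'+cc')$.

\begin{Lemma}[Exactness Lemma; proved in \S\ref{s:prex}]\label{l:ex}
(a) The map $\nu:S_n^+\to S_n$ is surjective.

(b) The above product makes $R_n$ an associative ring with $R_n^3=0$.
The formula $\zeta(1+c):=(\zeta_c,\id)$ defines a homomorphism, and the sequence
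$1+R_n\overset\zeta\to G_n^+\overset\nu\to G_n\to1$ is exact.
\end{Lemma}

{\bf Definition of the linking coefficient $\lambda$.}
Put $\Lambda_n:=[CY,CY[n+1]]$ and define
$$\lambda:S_n^+\to\Lambda_n\quad\text{by}\quad\lambda(h,\phi):=h_*\phi^{-1}.$$
The group $G_n^+$ acts on $\Lambda_n$ by the automorphisms $(g,u)v:=g_*vu^{-1}$, and $\lambda$ is equivariant.
Directly from the definitions,

\smallskip
{\bf (L)} $S_{n+1}=\lambda^{-1}(i_*)$, and $G_{n+1}$ is the stabilizer of $i_*$ in $G_n^+$.
\smallskip

So the groups fit into the following diagram, in which the row is exact and the column is exact as a sequence of pointed sets:
$$\xymatrix{
& G_{n+1}\ar[d]^{\subset} \\
1+R_n\ar[r]^\zeta & G_n^+\ar[r]^\nu\ar[d]^\lambda & G_n\ar[r] & 1\\
& (\Lambda_n,i_*)
}$$

An action of a group $G$ on an abelian group is {\it nilpotent} if some power of the augmentation ideal of $\Z[G]$ acts as zero.

\begin{Lemma}[Nilpotency Lemma; proved in \S\ref{s:prnil}]\label{l:nil}
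(a) The ideal $I\subset[CY,CY]$ of classes inducing zero in homology is nilpotent, and $U=1+I$.

(b) The action of $G_n^+$ on $\Lambda_n$ is nilpotent.
\end{Lemma}

{\bf Definition of a polycyclic sequence.}
Generators $g_1,\dots,g_r$ of a group form a {\it polycyclic sequence} if $\langle g_{j+1},\dots,g_r\rangle$ is normal in $\langle g_j,\dots,g_r\rangle$ for each $j$.
Trivial and repeated members are allowed.
We shall use the following immediate properties.

$\bullet$ An epimorphism takes a polycyclic sequence to a polycyclic sequence.

$\bullet$ For a group extension, lifts of a polycyclic sequence of the quotient, followed by a polycyclic sequence of the kernel, form a polycyclic sequence.

$\bullet$ Let $R$ be a nilpotent ring with finitely generated additive group.
List additive generators $c$ of $R$, then of $R^2$, and so on.
Then the elements $1+c$ form a polycyclic sequence of $1+R$, because $(1+R^j)/(1+R^{j+1})\cong R^j/R^{j+1}$.

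\begin{Lemma}[Orbit Lemma; proved in \S\ref{s:prorb}]\label{l:orb}
Let a group $G$ act nilpotently on a finitely generated abelian group $\Lambda$.
Suppose that we are given the automorphisms by which the members of a polycyclic sequence of $G$ act, and elements $v,v'\in\Lambda$.
Then one can decide whether $gv=v'$ for some $g\in G$.
If so, then one can write such an element $g$, and a polycyclic sequence of the stabilizer of $v'$, as words in the given sequence.
\end{Lemma}

\subsection{Proof of Theorem \ref{t:alg} using Lemmas \ref{l:gr}--\ref{l:orb}}\label{s:alg}

If $h:X\to Y$ induces $\varphi$, then $(ih,h_*)\in S_n$ for each $n$.
Conversely, let $(h,\phi)\in S_N$.
Since $\dim X\le N$, we can push $h$ into $Y$.
The inclusion $Y\to Y[N]$ is an isomorphism on $H_j$ for $j\le N$, so the resulting map induces $\varphi$.
Thus the answer is `no' if some $S_n$ is empty, and is `yes' if $S_N\ne\emptyset$.

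For $n=1,\dots,N$ the algorithm either finds that $S_n$ is empty, or constructs {\it an element of $S_n$ and a polycyclic sequence of $G_n$}.

\smallskip
{\it The base.}
The set $\Phi$ is the preimage of $\varphi$ under a computable homomorphism of finitely generated abelian groups.
If $\Phi$ is empty, or if some $\varphi_p$ is not the canonical isomorphism in degree 0, then answer `no'.

Otherwise observe that each $Y[1]_p$ is contractible.
So $[X,Y[1]]$ is a point, and an element of $[CX,CY[1]]$ is determined by its effect on $H_0$.
Hence $S_1=\Phi$ and $G_1=U$.
Lemma \ref{l:nil}.a gives a polycyclic sequence of $U$.

\smallskip
{\it The step from $n$ to $n+1$.}
By Lemma \ref{l:ex}.a, the known element of $S_n$ lifts to some $s\in S_n^+$.
We find $s$ by enumeration: we look for a map to $Y[n+1]$ with the required effect on $H_{n+1}$, together with a homotopy in $Y[n]$ to the known map.
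In the same way we lift the polycyclic sequence of $G_n$ to $G_n^+$.

The ring $R_n$ is computable.
For $c\in R_n$, the map $\zeta_c$ is explicit on the $(n+1)$-skeleton and is extended by enumeration.
Append to the lifts the $\zeta$-image of a polycyclic sequence of $1+R_n$.
By Lemma \ref{l:ex}.b we obtain a polycyclic sequence of $G_n^+$.

Compute $\Lambda_n$, the action of this sequence on $\Lambda_n$, and the elements $\lambda(s)$ and $i_*$.
Only the $(N+1)$-skeleton of $Y[n+1]$ is needed for this.
By Lemma \ref{l:gr}, $S_n^+=G_n^+s$.
So by (L) the set $S_{n+1}$ is non-empty if and only if $\lambda(s)$ and $i_*$ lie in the same orbit.
By Lemmas \ref{l:nil}.b and \ref{l:orb} this is decidable.
In the affirmative case the Orbit Lemma provides $g\in G_n^+$ with $gs\in S_{n+1}$, and a polycyclic sequence of the stabilizer $G_{n+1}$.
\qed

\subsection{Proof of the Group Structure Lemma \ref{l:gr}}\label{s:prgr}

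{\it If $(h,\phi)\in S_n$, then $h$ is a Postnikov section.}
Indeed, $i:Y\to Y[n]$ is an isomorphism on $H_j$ for $j\le n$ and an epimorphism on $H_{n+1}$.
Since $h_*=i_*\phi$, the same holds for $h$.
Now apply the Whitehead theorem.

\smallskip
{\it If $(h,\phi)\in S_n^+$, then $h$ is a Postnikov section.}
Indeed, $h$ is an isomorphism on $H_j$ for $j\le n+1$.
So $h$ is an isomorphism on $\pi_j$ for $j\le n$ and an epimorphism on $\pi_{n+1}$.

The map $h':X\to Y[n]$ is a Postnikov section, and $\pi_{n+1}(Y[n])=\pi_{n+2}(Y[n])=0$.
So by the relative Hurewicz theorem $\pi_{n+1}(X_p)$ is isomorphic to $H_{n+2}$ of the mapping cone of $h'_*:CX_p\to CY[n]_p$.
Likewise, $\pi_{n+1}(Y_p)$ is isomorphic to $H_{n+2}$ of the mapping cone of $i_*:CY_p\to CY[n]_p$.
These cones are equivalent because $h'_*=i_*\phi$.
Therefore $\pi_{n+1}(X_p)\cong\pi_{n+1}(Y_p)$.
An epimorphism between isomorphic finitely generated abelian groups is an isomorphism, so $h$ is an isomorphism on $\pi_{n+1}$.

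\smallskip
Apply these two assertions to $X=Y$.
We see that $G_n$ consists of the pairs $(g,u)$, where $g$ is a self-equivalence of $Y[n]$, $u\in U$ and $g_*i_*=i_*u$.
These pairs form a group, which acts on $S_n$.

A self-map $g$ of $Y[n+1]$ extends to a self-map $\overline g$ of $Y[n]$, uniquely up to homotopy.
The set $G_n^+$ consists of the pairs $(g,u)$, where $g$ is a self-equivalence of $Y[n+1]$ acting identically on $H_{n+1}$ and $(\overline g,u)\in G_n$.
So $G_n^+$ is a group acting on $S_n^+$, and $\nu(g,u)=(\overline g,u)$ is a homomorphism.

Let $(h_0,\phi_0),(h_1,\phi_1)\in S_n$.
By (P) there is $g$ with $h_1=gh_0$, and $g$ is an equivalence.
Put $u:=\phi_1\phi_0^{-1}\in U$.
Then $g_*i_*\phi_0=h_{1*}=i_*\phi_1$, so $(g,u)\in G_n$.
Thus $S_n$ is at most one orbit.

For two elements of $S_n^+$ define $g$ and $u$ in the same way.
Since $h_1'=\overline gh_0'$, the preceding computation gives $(\overline g,u)\in G_n$.
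The maps $h_0$ and $h_1$ induce the same isomorphism on $H_{n+1}$, so $g$ acts identically on $H_{n+1}$.
Hence $(g,u)\in G_n^+$.
\qed

\subsection{Proof of the Exactness Lemma \ref{l:ex}}\label{s:prex}

Put $A:=Y[n+1]$ and $B:=Y[n]$.
These complexes have the same $(n+1)$-skeleton.
We have $\pi_j(B_p,A_p)=0$ for $j\ne n+2$, and $\pi_{n+2}(B_p,A_p)\cong H_{n+2}(B_p,A_p)$.

\smallskip
{\it Proof of (a).}
Take $(h,\phi)\in S_n$.
We may assume that $h$ is cellular.
Denote by the same letters $h$ and $\phi$ chain maps to $CB$ representing $h_*$ and $i_*\phi$.
Then $\phi$ takes values in $CA$, and
$$h-\phi=\partial D+D\partial\quad\text{for some chain homotopy }D.$$
For an $(n+1)$-cell $e$ with label $p$, the chain $De$ is a relative cycle.
So it defines a class
$$[De]\in H_{n+2}(B_p,A_p)\cong\pi_{n+2}(B_p,A_p).$$
Deform $h$ on $e$, relative to $\partial e$, across a disk representing $-[De]$.
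Do this for all $(n+1)$-cells, and extend the deformation to a cellular homotopy of $h$.
The track of this homotopy is added to $D$.
So we may assume that $[De]=0$ for each $e$.
Then
$$Dz\in C_{n+2}A_p+\partial C_{n+3}B_p\quad\text{for each}\quad z\in C_{n+1}X_p.\eqno(*)$$

For an $(n+2)$-cell $e'$ with label $p$ we have $he'=\phi e'+\partial De'+D\partial e'$.
By $(*)$ this chain is zero in $H_{n+2}(B_p,A_p)$.
Hence $h|_{e'}$ can be pushed into $A_p$ relative to $\partial e'$.
The cells of higher dimension can be pushed into $A$ as well, since the higher relative homotopy groups vanish.
We obtain a map $\widetilde h:X\to A$ that is homotopic to $h$ in $B$ and equals $h$ on the $(n+1)$-skeleton.

For a cycle $z\in C_{n+1}X_p$ we have $\widetilde hz-\phi z=\partial Dz$.
By $(*)$ this is a boundary in $A_p$.
Hence $(\widetilde h,\phi)\in S_n^+$.
\qed

\smallskip
{\it Proof of (b).}
The product on $R_n$ is biadditive, and $(cc')_*=\overline c\circ c'_*$.
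So $cc'\in R_n$ and
$$\overline{cc'}=\overline c\circ\overline{c'}=c_*\circ(\hur\circ\,c'_*)\circ\hur=0.$$
Hence $(cc')c''=0=c(c'c'')$.

Each map $\zeta_c$ is homotopic to the inclusion in $B$, because $\pi_j(B)=0$ for $j>n$.
Conversely, let $g:Y\to A$ be homotopic to the inclusion in $B$.
On the $n$-skeleton of $Y$ the homotopy can be pushed into $A$.
So we may assume that $g$ is the inclusion on the $n$-skeleton.
Then the difference cochain $c$ of $g$ and the inclusion is a cocycle, and $g$ is homotopic to $\zeta_c$.

On $H_{n+1}(Y)$ the map $\zeta_c$ induces $i_*(\id+\hur\circ\,c_*)$, and $i_*$ is an isomorphism there.
Therefore $\ker\nu=\{(\zeta_c,\id):c\in R_n\}$.

The self-map of $A$ corresponding to $\zeta_c$ acts on $\pi_{n+1}$ as $\id+\overline c$.
So the difference cochain of $\zeta_c\zeta_{c'}$ and $\zeta_c$ is $c'+cc'$.
Hence $\zeta_c\zeta_{c'}=\zeta_{c+c'+cc'}$, that is, $\zeta$ is a homomorphism.
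Finally, $\nu$ is surjective by (a) for $X=Y$.
\qed

\subsection{Proof of the Nilpotency Lemma \ref{l:nil}}\label{s:prnil}

We use the following two facts.

\smallskip
{\bf (N)} {\it Let a group act on a simply connected CW complex $Z$ by homotopy classes of self-equivalences, and let $r\le\infty$.
The action is nilpotent on each $\pi_j(Z)$, $j\le r$, if and only if it is nilpotent on each $H_j(Z)$, $j\le r$.}

This is the Hurewicz theorem modulo the class of nilpotent modules; see \cite[Ch.~II, \S2]{HMR}, \cite{DZ}.

\smallskip
{\bf (G)} {\it Let $Z$ be a $P$-complex, and let $a_0,\dots,a_N\in[CZ,CZ]$ induce zero on $H_j$ for $j\le N$.
Then $a_N\dots a_0v=0$ for each $v\in[CY,CZ]$.}

Indeed, suppose that a chain map $w:CY\to CZ$ vanishes in degrees less than $j$.
For a $j$-cell $e$ with label $p$, the chain $we$ is a cycle in $CZ_p$.
So $a_jwe$ is a boundary in $CZ_p$.
Hence $a_jw$ is chain homotopic to a map vanishing in degrees at most $j$.
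Since $\dim Y\le N$, assertion (G) follows by induction.

\smallskip
{\it Proof of (a).}
By (G) for $Z=Y$ and $v=\id$ we have $I^{N+1}=0$.
The equality $U=1+I$ holds by definition.
\qed

\smallskip
{\it Proof of (b).}
The first components of the elements of $G_n^+$ act identically on $H_j(Y[n+1])$ for $j\le n+1$.
By (N) they act nilpotently on $\pi_j(Y[n+1])$ for $j\le n+1$, that is, on all non-zero homotopy groups.
By (N) again they act nilpotently on every homology group.

So some power $J^r$ of the augmentation ideal $J\subset\Z[G_n^+]$ annihilates $H_j(Y[n+1]_p)$ for all $j\le N$ and all $p$.
By (G), the ideal $J^{r(N+1)}$ annihilates $\Lambda_n$ under the action $v\mapsto g_*v$.
By (a), the action $v\mapsto vu^{-1}$ is nilpotent too.
These two actions commute, so their product is nilpotent.
\qed

\subsection{Proof of the Orbit Lemma \ref{l:orb}}\label{s:prorb}

Let $g_1,\dots,g_r$ be the given sequence.
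Compute the subgroups $\Lambda^0:=\Lambda$ and $\Lambda^{j+1}:=\sum_l(g_l-1)\Lambda^j$.
They are invariant, $G$ acts identically on $\Lambda^j/\Lambda^{j+1}$, and $\Lambda^j=0$ for large $j$.

Let $H_j$ be the stabilizer of $v'$ modulo $\Lambda^j$, so that $H_0=G$.
Assume by induction that we have moved $v$ in its orbit so that $v-v'\in\Lambda^j$, and that we know a polycyclic sequence $h_1,\dots,h_t$ of $H_j$.
The formula $\delta(h):=hv'-v'$ defines a homomorphism $\delta:H_j\to\Lambda^j/\Lambda^{j+1}$ with kernel $H_{j+1}$.

If $hv\equiv v'\pmod{\Lambda^{j+1}}$, then $h\in H_j$.
For $h\in H_j$ we have $hv\equiv v+\delta(h)\pmod{\Lambda^{j+1}}$.
So we must check whether $v'-v$ lies in the subgroup generated by $\delta(h_1),\dots,\delta(h_t)$.
If it does not, then the orbits are different.
Otherwise we find $h$ and replace $v$ with $hv$.

It remains to find a polycyclic sequence of $\ker\delta$.
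Put $Q_l:=\langle h_l,\dots,h_t\rangle$ and $Q_{t+1}:=1$.
Compute a generator $e_l$ of the group $\{e\in\Z:e\delta(h_l)\in\delta(Q_{l+1})\}$, and a word $w_l\in Q_{l+1}$ such that $\delta(h_l^{e_l}w_l)=0$.
Each element of $Q_l$ has the form $h_l^ew$ with $w\in Q_{l+1}$.
So $Q_l\cap\ker\delta$ is generated by $h_l^{e_l}w_l$ and the normal subgroup $Q_{l+1}\cap\ker\delta$.
Hence the elements $h_l^{e_l}w_l$ form the required sequence.
\qed

\subsection{Proof of Theorem \ref{t:crit}}\label{s:crit}

Put $X:=X(f)$, $Y:=X(g)$ and $\varphi:=\varphi^{fg}$.
We identify $K$ with $fK$ in the source sphere and with $gK$ in the target sphere.

\smallskip
{\bf Definition of the map $\widehat h$.}
In the triangulation $T'$ each point of the source sphere is $(1-t)x+ty$, where $t\in[0,1]$, $x\in\alpha$ and $y\in X_\alpha$ for some $\alpha\in P$.
Here $t$ is unique, $x$ is unique for $t<1$, and $y$ is unique for $t>0$.
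The same holds for the target sphere and $Y$.
For a $P$-map $h:X\to Y$ define
$$\widehat h:S^m\to S^m\quad\text{by}\quad\widehat h((1-t)x+ty):=(1-t)x+th(y).$$
This map is continuous, is the identity on $K$, and takes the complement of $K$ to the complement of $K$.

\begin{Lemma}[Degree Lemma]\label{l:deg}
A $P$-map $h$ induces $\varphi$ if and only if $\deg\widehat h=1$.
For a maximal simplex $\alpha$ of $K$, the number $\deg\widehat h$ equals the degree of the map of spheres $h:X_\alpha\to Y_\alpha$.
\end{Lemma}

\begin{proof}
On the star of $\alpha\in P$ the map $\widehat h$ is the join of $\id_\alpha$ and a map $h^\alpha$ between the links of $\alpha$ in the two spheres.
We have $\deg h^\alpha=\deg\widehat h$.
This is trivial for $\alpha=\emptyset$.
Otherwise it holds because the barycenter of $\alpha$ has a single preimage, so that the degree equals the local degree there.

The map $h^\alpha$ is the identity on $\lk_K\alpha$, takes the complement of $\lk_K\alpha$ to the complement of $\lk_K\alpha$, and equals $h$ on $X_\alpha$.
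If its degree is 1, then it commutes with Alexander duality by the naturality of the cap product.
So $h$ induces $\varphi_\alpha$.

For maximal $\alpha$ the links are $X_\alpha$ and $Y_\alpha$, and $\varphi_\alpha$ matches their orientations.
This gives the second assertion and the `only if' part of the first one.
\end{proof}

The implication $(1)\Rightarrow(2)$ is clear.

\smallskip
{\it Proof of $(2)\Rightarrow(3)$.}
For $0<\varepsilon<1$ define $s_\varepsilon:X\to S^m-K$ as follows.
If $\gamma\cap K\ne\emptyset$, then send the vertex $\widehat\gamma$ to $(1-\varepsilon)\widehat{\gamma\cap K}+\varepsilon\widehat\gamma$, which is an interior point of $\gamma$.
Keep the other vertices fixed, and extend linearly inside the simplices of $T$.

Let $\alpha\ne\emptyset$.
As $\varepsilon\to0$, the restriction of $s_\varepsilon$ to $X_\alpha$ converges uniformly to a map into the open star of $\alpha$ in $K$.
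Denote by $O_\alpha$ the open star of $\alpha$ in the triangulation $T'$ of the target sphere.
Since $F$ is continuous and is the identity on $K$, for small $\varepsilon$ we have $Fs_\varepsilon(X_\alpha)\subset O_\alpha-K$ for all $\alpha\ne\emptyset$.

Define $q:S^m-K\to Y$ by $q((1-t)x+ty):=y$.
Then $q(O_\alpha-K)\subset Y_\alpha$.
Hence $h:=qFs_\varepsilon$ is a $P$-map.

Take a maximal simplex $\alpha$ of dimension $j$.
In both spheres choose coordinates $(x,z)\in\R^j\times\R^{m-j}$ centered at $\widehat\alpha$, in which $K$ is given by $z=0$ and $x$ is the same coordinate on $\alpha$.
Write $F=(F_1,F_2)$.
Then $F_1(x,0)=x$, and $F_2(x,z)=0$ if and only if $z=0$.
Deform $F_1$ linearly to $x$, and then deform $F_2(x,z)$ to $F_2(0,z)$.
No new zeros appear.
So the degree of $z\mapsto F_2(0,z)$ on a small sphere equals the local degree of $F$ at $\widehat\alpha$, which is $\deg F=1$.

The map $s_\varepsilon|_{X_\alpha}$ is a small meridian sphere of $\alpha$, and $q$ is the projection of $O_\alpha-K$ onto a meridian sphere.
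Thus $h:X_\alpha\to Y_\alpha$ has degree 1.
By the Degree Lemma \ref{l:deg}, $h$ induces $\varphi$.
\qed

\smallskip
For the remaining implication we need the following known results.
Place the vertices of $K$ at the basis vectors of a Euclidean space, and let $O(K):=\{sx:s\ge0,\ x\in K\}$ be the open cone.
Denote by $\L$ the periodic quadratic $L$-spectrum of $\Z$; its zeroth space is $\Z\times G/TOP$.

\smallskip
{\bf (S)} {\it Bounded surgery with trivial local fundamental groups} \cite{FP}; see also \cite[Appendix C]{Ra92}, \cite{We94}.
Let $W$ be an oriented topological $m$-manifold without boundary, $m\ge5$.
Let $\kappa:W\to O(K)$ be a proper surjection whose point preimages are simply connected compact polyhedra.
A homotopy is {\it bounded} if the $\kappa$-images of its tracks have uniformly bounded diameters.
Let $\mathcal S$ be the set of bounded homotopy equivalences from $m$-manifolds to $W$, up to homeomorphism of the source and bounded homotopy.
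Then there is an exact sequence
$$H^{-1}(W;\L)\overset{\theta_1}\to\widetilde H_m(K;\L)\to\mathcal S\to[W,G/TOP]\overset{\theta_0}\to\widetilde H_{m-1}(K;\L).$$
Here $[W,G/TOP]\subset H^0(W;\L)$, and $\theta_j$ is the composition of Poincar\'e duality and of the map induced by $\kappa$ in locally finite homology:
$$H^{-j}(W;\L)\cong H^{lf}_{m+j}(W;\L)\overset{\kappa_*}\to H^{lf}_{m+j}(O(K);\L)\cong\widetilde H_{m+j-1}(K;\L).$$

{\bf (K)} For $m\ge5$ each orientation-preserving homeomorphism of $S^m$ is topologically isotopic to the identity \cite{Ki69}.

\smallskip
{\bf (A)} Let $e:K\to S^m$ be a topological embedding and $\dim K\le m-3$.
Then there are PL embeddings arbitrarily close to $e$ \cite{Br72}, and any two PL embeddings sufficiently close to $e$ are PL isotopic \cite{Ed75}.

\smallskip
{\it Proof of $(3)\Rightarrow(1)$.}
Let $h$ induce $\varphi$.
Since $X$ and $Y$ are simply connected, $h$ is a $P$-homotopy equivalence.
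Put $W':=S^m-fK$ and $W:=S^m-gK$.
On both manifolds define a map to $O(K)$ by
$$\kappa((1-t)x+ty):=\frac{1-t}t\,x.$$
These maps are proper and surjective.
Their point preimages are homeomorphic to the complexes $X_\alpha$ and $Y_\alpha$, so (S) applies.
A sequence in $W'$ or $W$ converges to $x\in K$ if and only if its $\kappa$-image goes to infinity with direction converging to $x$.

The construction of $\widehat h$ applies to a $P$-homotopy inverse of $h$ and to the two $P$-homotopies.
All the resulting maps commute with $\kappa$.
So $\widehat h:W'\to W$ represents an element of $\mathcal S$.

Let us prove that {\it $\mathcal S$ is a point.}
The map $\kappa$ extends by the identity of $K$ to a map from $S^m$ to the closed cone over $K$.
Hence $\kappa_*$ is the boundary homomorphism
$$\partial:H_{m+j}(S^m,K;\L)\to\widetilde H_{m+j-1}(K;\L).$$
The inclusion $K\to S^m$ is null-homotopic, so $\partial$ is surjective.
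Thus $\theta_1$ is surjective.

Under Poincar\'e duality, the kernel of $\partial$ for $j=0$ is the image of the restriction $H^0(S^m;\L)\to H^0(W;\L)$.
The inclusion $W\to S^m$ is null-homotopic, so this image consists of the classes of constant maps.
Since $G/TOP$ is connected, the only such class in $[W,G/TOP]$ is zero.
Thus $\theta_0^{-1}(0)=0$.
By exactness, $\mathcal S$ is a point.

So $\widehat h:W'\to W$ is boundedly homotopic to a homeomorphism.
By the above description of convergence, this homeomorphism and the homotopy extend continuously by the identity of $K$.
We obtain a homeomorphism $F:S^m\to S^m$ such that $Ff=g$ and $F$ is homotopic to $\widehat h$.
By the Degree Lemma \ref{l:deg}, $F$ preserves orientation.
So by (K) there is a path of topological embeddings from $f$ to $g$.

By (A), the PL embeddings sufficiently close to a topological embedding determine a PL isotopy class.
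This class is a locally constant function of the topological embedding, and for a PL embedding it is its own class.
Therefore $f$ and $g$ are PL isotopic.
\qed

\begin{thebibliography}{FFWZ}

\bibitem[Br57]{Br57} E. H. Brown, {\it Finite computability of Postnikov complexes,} Ann. of Math. 65 (1957), 1--20.

\bibitem[Br72]{Br72} J. L. Bryant, {\it Approximating embeddings of polyhedra in codimension three,} Trans. Amer. Math. Soc. 170 (1972), 85--95.

\bibitem[CKM]{CKM} M. \v Cadek, M. Kr\v c\'al, J. Matou\v sek, L. Vok\v r\'inek, U. Wagner, {\it Extendability of continuous maps is undecidable,} Discrete Comput. Geom. 51 (2014), 24--66.

\bibitem[CKV]{CKV} M. \v Cadek, M. Kr\v c\'al, L. Vok\v r\'inek, {\it Algorithmic solvability of the lifting-extension problem,} Discrete Comput. Geom. 57 (2017), 915--965.

\bibitem[CW91]{CW91} S. Cappell, S. Weinberger, {\it Classification de certains espaces stratifi\'es,} C. R. Acad. Sci. Paris 313 (1991), 399--401.

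\bibitem[DZ]{DZ} E. Dror, A. Zabrodsky, {\it Unipotency and nilpotency in homotopy equivalences,} Topology 18 (1979), 187--197.

\bibitem[Ed75]{Ed75} R. D. Edwards, {\it The equivalence of close piecewise-linear embeddings,} General Topology Appl. 5 (1975), 147--180.

\bibitem[FFWZ]{FFWZ} M. Filakovsk\'y, P. Franek, U. Wagner, S. Zhechev, {\it Computing simplicial representatives of homotopy group elements,} J. Appl. Comput. Topol. 2 (2018), 177--231.

\bibitem[FP]{FP} S. Ferry, E. K. Pedersen, {\it Epsilon surgery theory,} in: Novikov conjectures, index theorems and rigidity, Vol.~2, London Math. Soc. Lecture Note Ser. 227 (1995), 167--226.

\bibitem[FV]{FV} M. Filakovsk\'y, L. Vok\v r\'inek, {\it Are two given maps homotopic? An algorithmic viewpoint,} Found. Comput. Math. 20 (2020), 311--330.

\bibitem[FWZ]{FWZ} M. Filakovsk\'y, U. Wagner, S. Zhechev, {\it Embeddability of simplicial complexes is undecidable,} Proc. SODA 2020.

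\bibitem[Ha66]{Ha66} A. Haefliger, {\it Enlacements de sph\`eres en codimension sup\'erieure \`a 2,} Comment. Math. Helv. 41 (1966), 51--72.

\bibitem[HMR]{HMR} P. Hilton, G. Mislin, J. Roitberg, {\it Localization of nilpotent groups and spaces,} North-Holland, 1975.

\bibitem[Ki69]{Ki69} R. Kirby, {\it Stable homeomorphisms and the annulus conjecture,} Ann. of Math. 89 (1969), 575--582.

\bibitem[MW]{MW} F. Manin, S. Weinberger, {\it Algorithmic aspects of immersibility and embeddability,} arXiv:1812.09413.

\bibitem[NW96]{NW96} A. Nabutovsky, S. Weinberger, {\it Algorithmic unsolvability of the triviality problem for multidimensional knots,} Comment. Math. Helv. 71 (1996), 426--434.

\bibitem[NW99]{NW99} A. Nabutovsky, S. Weinberger, {\it Algorithmic aspects of homeomorphism problems,} Contemp. Math. 231 (1999), 245--250.

\bibitem[Ra92]{Ra92} A. Ranicki, {\it Algebraic $L$-theory and topological manifolds,} Cambridge Univ. Press, 1992.

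\bibitem[Sk06]{Sk06} A. Skopenkov, {\it Embedding and knotting of manifolds in Euclidean spaces,} arXiv:math/0604045.

\bibitem[Sk15]{Sk15} A. Skopenkov, {\it Classification of knotted tori,} arXiv:1502.04470.

\bibitem[Sk20]{Sk20} A. Skopenkov, {\it Extendability of simplicial maps is undecidable,} arXiv:2008.00492.

\bibitem[Wa70]{Wa70} C. T. C. Wall, {\it Surgery on compact manifolds,} Academic Press, 1970.

\bibitem[We67]{We67} C. Weber, {\it Plongements de poly\`edres dans le domaine m\'etastable,} Comment. Math. Helv. 42 (1967), 1--27.

\bibitem[We94]{We94} S. Weinberger, {\it The topological classification of stratified spaces,} Univ. of Chicago Press, 1994.

\end{thebibliography}

\end{document}
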